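\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\ma}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
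\newcommand{\tW}{\widetilde{\mathcal W}}
\newcommand{\s}{\simeq}

\title[Affine $R$-groups and reduced $C^*$-algebras]{Affine $R$-groups and the reduced $C^*$-algebras of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the reduced $C^*$-algebra and the Schwartz algebra of every reductive $p$-adic group up to Morita equivalence. Each block is a twisted crossed product for a finite group acting on a product of simplices and a torus, and the stabilizers of the action are the Knapp--Stein $R$-groups. This is a $p$-adic counterpart of Wassermann's theorem, with no hypothesis on the block. As an application, we show that the $K$-theory of the reduced $C^*$-algebra and that of the Hecke algebra can have torsion of any order.
\end{abstract}

\maketitle

\section{Introduction}

A representation induced from the discrete series decomposes according to its Knapp--Stein $R$-group. For real reductive groups, Wassermann \cite{Was87} showed that $R$-groups determine the whole reduced $C^*$-algebra: each block is Morita equivalent to the crossed product of a commutative algebra by an $R$-group. The problem of finding such a description for $p$-adic groups goes back to Plymen \cite{Ply87, Ply90}. It was solved for $GL_n$, for various blocks of $SL_n$ and for principal series blocks of Chevalley groups \cite{Ply87, LP91, JP10, KP13}. Afgoustidis and Aubert \cite{AA22} solved it under a geometric assumption on stabilizers, and found which blocks of quasi-split classical groups satisfy the assumption. For an arbitrary block, Opdam and Solleveld \cite{OS13} obtained a crossed product after localizing the Schwartz algebra at one point. We also recall work of Clare and Crisp, not used here, which compares a block with an ideal in a larger crossed product. In this paper we solve the problem for all blocks of all groups.

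Let $G$ be the group of rational points of a connected reductive group over a non-archimedean local field $F$. Let $\sigma$ be a discrete series representation of a Levi subgroup $M$. Its unitary unramified twists $\sigma_\lambda$ form a compact torus, and they determine a block of $C_r^*(G)$ and a block of the Schwartz algebra $\cS(G)$. At each point the stabilizer in the Weyl group splits as $W(\sigma_\lambda)=W'(\sigma_\lambda)\rtimes R_{\sigma_\lambda}$. The difficulty, which does not arise for real groups, is that these splittings are not compatible with one another. A reflection may lie in $W'$ at one point and in the $R$-group at another, as happens already for $SL_2(F)$. There may also be no point fixed by the whole stabilizer of the torus \cite{Roc02}.

We attach to the block a finite group $\Gamma$, a $2$-cocycle $c$ of $\Gamma$, and an action of $\Gamma$ on a space $X$ which is a product of closed simplices and a compact torus. The stabilizers of this action are the groups $R_{\sigma_\lambda}$. Our main result (Theorem \ref{main}) is that the two blocks are Morita equivalent to
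\[
C(X)\rtimes_{\bar c}\Gamma \qquad\text{and}\qquad C^\infty(X)\rtimes_{\bar c}\Gamma,
\]
respectively. When $G$ is quasi-split and $\sigma$ is generic, the cocycle may be dropped. There is no restriction on the characteristic or the residual characteristic of $F$. It follows that $K_*(C_r^*(G))$ is, integrally, a direct sum of twisted equivariant $K$-groups of tori (Corollary \ref{ktheory}).

We use this to decide whether these $K$-groups are always torsion-free. They are free for general linear, symplectic and special orthogonal groups \cite{Ply87, Sol18, Sol19}. For general $G$, Solleveld \cite{Sol24} computed them modulo torsion, in accordance with a conjecture of \cite{ABPS17}. Likewise, Dat \cite{Dat00} described $K_0$ of the Hecke algebra $\cH(G)$ modulo torsion. We know of no earlier example in which torsion is present. We show that $K_1(C_r^*(SL_6(F)))$ has torsion for every finite extension $F$ of $\QQ_p$, and that elements of any given order occur in $K_0(C_r^*(SL_n(F)))$ and in $K_0(\cH(SL_n(F)))$ for suitable $n$ and $F$ (Theorem \ref{torsion}). We do not decide the integral form of the conjecture of \cite{ABPS17}.

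We use the Knapp--Stein theory of $R$-groups, which Choiy and Goldberg \cite{CG} apply to inner forms. In this theory one treats separately the stabilizer of $\sigma$ and the zeros of the rank one Plancherel measures, observes that these two data determine the $R$-group, and then deals with the cocycle. We carry out the same three steps for all $\sigma_\lambda$ at once, on the universal cover of the torus. The stabilizer becomes a crystallographic group, and the zeros become an arrangement of affine hyperplanes. The role of the $R$-group is then taken by the stabilizer of an alcove, which we call the affine $R$-group. Alcoves were used for the unramified principal series by Kamran and Plymen \cite{KP13}, and a similar splitting of an affine group, acting on an apartment, occurs in the work of Morris \cite{Mor93}.

Section \ref{pre} fixes notation, normalizes the intertwining operators and states the theorems of harmonic analysis that we use. Affine $R$-groups are defined in Section \ref{structure}, where the main theorem is proved. Section \ref{sec torsion} treats torsion. Appendix \ref{app} constructs the supercuspidal representations needed there.

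\section{Preliminaries}\label{pre}

\subsection{Basic notation}
Let $F$ and $G$ be as in the introduction. We fix a maximal split torus $A_0$ and a special maximal compact subgroup $K$ in good position relative to $A_0$. Let $M\supset A_0$ be a Levi subgroup, and let $\cP(M)$ be the set of parabolic subgroups with Levi component $M$. Every element of $W_M=N_G(M)/M$ has a representative in $K$.

The group $W_M$ acts faithfully on $\ma=X^*(M)_F\otimes\RR$, and we fix an invariant inner product. There is a homomorphism $\lambda\mapsto\chi_\lambda$ from $\ma$ onto the group of unitary unramified characters of $M$, given by $\chi_{\theta\otimes t}(m)=|\theta(m)|^{it}$. Its kernel is a lattice $\Lambda_0$. For $Q\in\cP(M)$, let $\Phi(Q)$ be the set of reduced roots of $Q$ with respect to the split component of $M$. A reduced root $\alpha$ determines a Levi subgroup $M_\alpha$ in which $M$ is maximal, and a hyperplane $\ma_\alpha=X^*(M_\alpha)_F\otimes\RR$ of $\ma$.

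We fix a unitary discrete series representation $\sigma$ of $M$, and put $\sigma_\lambda=\sigma\otimes\chi_\lambda$. By restriction of functions to $K$, the normalized induced representation $i_Q(\sigma_\lambda)$ is realized on a pre-Hilbert space $H_Q$ independent of $\lambda$. We fix $P\in\cP(M)$ and write $H=H_P$ and $\pi_\lambda=i_P(\sigma_\lambda)$. A family of intertwining operators is called analytic if it is real analytic on the $K_0$-fixed vectors, for every open subgroup $K_0$ of $K$.

For functions $A$ and $B$ of $\lambda$, we write $A\doteq B$ if $A=zB$ for a nonzero scalar $z$ \emph{independent of $\lambda$}. The circle group is $\TT$. Stabilizers of points are denoted by subscripts.

\subsection{Intertwining operators}
Let $J_{Q'|Q}(\lambda):H_Q\to H_{Q'}$ be the standard intertwining operator from $i_Q(\sigma_\lambda)$ to $i_{Q'}(\sigma_\lambda)$. Let $\mu_\alpha(\lambda)=\mu_{-\alpha}(\lambda)$ be the rank one Plancherel measure of $\sigma_\lambda$ in $M_\alpha$. Both are nonzero rational functions of $\chi_\lambda$. We use the following properties \cite[IV.1, IV.3, V.2]{Wal03}.
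\begin{enumerate}[(J1)]
\item The function $\mu_\alpha$ is regular and nonnegative on $\ma$, and is invariant under translation by $\ma_\alpha$. If $\Phi(Q)\setminus\Phi(Q')=\{\alpha\}$, then $J_{Q'|Q}$ is also invariant under translation by $\ma_\alpha$.
\item We have $J_{Q|Q}=1$ and $J_{Q'|Q}(\lambda)^*\doteq J_{Q|Q'}(\lambda)$.
\item We have $J_{Q''|Q'}J_{Q'|Q}\doteq\big(\prod_\alpha\mu_\alpha^{-1}\big)J_{Q''|Q}$, where $\alpha$ runs over the roots in $\Phi(Q)\cap\Phi(Q'')$ which are not in $\Phi(Q')$.
\end{enumerate}

Let $\cW$ be the set of affine transformations
\[
\gamma:\lambda\mapsto w\lambda+\nu \qquad (w\in W_M,\ \nu\in\ma)
\]
such that ${}^w\sigma\s\sigma_\nu$. Equivalently, ${}^w(\sigma_\lambda)\s\sigma_{\gamma\lambda}$ for all $\lambda$, so $\cW$ is a group. A comparison of central characters shows that its translation subgroup contains $\Lambda_0$ with finite index. Hence $\cW$ acts properly on $\ma$, with compact quotient. Taking linear parts gives an isomorphism
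\begin{equation}\label{stab}
\cW_\lambda\s W(\sigma_\lambda):=\{w\in W_M:{}^w(\sigma_\lambda)\s\sigma_\lambda\}.
\end{equation}
By transport of structure, for $\gamma\in\cW$ with linear part $w$ we have
\begin{equation}\label{mu inv}
\mu_{w\alpha}(\gamma\lambda)\doteq\mu_\alpha(\lambda).
\end{equation}

\begin{pro}\label{operators}
For $\gamma\in\cW$ there are unitary operators $U_\gamma(\lambda)$ on $H$, analytic and $2\Lambda_0$-periodic in $\lambda$, which intertwine $\pi_\lambda$ with $\pi_{\gamma\lambda}$ and satisfy
\[
U_\gamma(\gamma'\lambda)\,U_{\gamma'}(\lambda)\doteq U_{\gamma\gamma'}(\lambda).
\]
For $\gamma\in\Lambda_0$ we may take $U_\gamma=1$.
\end{pro}

\begin{proof}
By (J1), $\mu_\alpha$ is a nonnegative analytic function of one real variable. Its zeros have even order, so it has a real analytic square root $m_\alpha=m_{-\alpha}$, which may change sign. Two analytic functions on $\ma$ with proportional squares are proportional. Thus $m_{w\alpha}(\gamma\lambda)\doteq m_\alpha(\lambda)$ by \eqref{mu inv}. In the same way $m_\alpha(\lambda+\nu)=\pm m_\alpha(\lambda)$ for $\nu\in\Lambda_0$, so $m_\alpha$ is $2\Lambda_0$-periodic. Put
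\[
\cJ_{Q'|Q}(\lambda)=\Big(\prod_{\alpha\in\Phi(Q)\setminus\Phi(Q')}m_\alpha(\lambda)\Big)J_{Q'|Q}(\lambda).
\]
Then (J3) gives $\cJ_{Q''|Q'}\cJ_{Q'|Q}\doteq\cJ_{Q''|Q}$.

Suppose that $Q$ and $Q'$ are adjacent. On $K_0$-fixed vectors, $\cJ_{Q'|Q}$ is a matrix function of one variable, meromorphic near the real axis. By (J2) and (J3) it is a fixed multiple of a unitary matrix at every real point outside a discrete set. It therefore has no real pole, and it is that multiple of a unitary matrix at every real point. Composing along a gallery, we see that every $\cJ_{Q'|Q}$ is analytic and is a constant multiple of a unitary operator. We rescale it to be unitary.

Let $\gamma\lambda=w\lambda+\nu$. Choose a representative $\dot w\in K$ and a unitary isomorphism $\iota:{}^{\dot w}\sigma\to\sigma_\nu$, taking both to be $1$ if $\gamma\in\Lambda_0$. The formula
\[
(\ell_\gamma f)(k)=\iota f(\dot w^{-1}k)
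\]
defines unitary maps $H_Q\to H_{wQ}$. They do not depend on $\lambda$, and they intertwine $i_Q(\sigma_\lambda)$ with $i_{wQ}(\sigma_{\gamma\lambda})$. Unramified characters are trivial on $M\cap K$, so Schur's lemma gives $\ell_\gamma\ell_{\gamma'}\doteq\ell_{\gamma\gamma'}$. The integral defining $J_{Q'|Q}$ and the invariance of the $m_\alpha$ give
\[
\ell_\gamma\,\cJ_{Q'|Q}(\lambda)\doteq\cJ_{wQ'|wQ}(\gamma\lambda)\,\ell_\gamma .
\]
Now put $U_\gamma(\lambda)=\cJ_{P|wP}(\gamma\lambda)\ell_\gamma$. If $\gamma'$ has linear part $w'$, then
\[
U_\gamma(\gamma'\lambda)U_{\gamma'}(\lambda)\doteq
\cJ_{P|wP}(\gamma\gamma'\lambda)\,\cJ_{wP|ww'P}(\gamma\gamma'\lambda)\,\ell_\gamma\ell_{\gamma'}\doteq U_{\gamma\gamma'}(\lambda).\qedhere
\]
\end{proof}

Any other normalization of the standard operators which is continuous and invertible near $\lambda$ is proportional to ours on a dense set, and hence at $\lambda$. The next two theorems are therefore independent of the normalization.

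\subsection{$R$-groups}
If $\mu_\alpha(\lambda)=0$, then $W_M$ contains the reflection $s_\alpha$ in $\ma_\alpha$, and $s_\alpha\in W(\sigma_\lambda)$ \cite[IV.1, IV.2]{Wal03}, \cite[5.4.2]{Sil79}. The subgroup $W'(\sigma_\lambda)$ generated by these reflections is normal in $W(\sigma_\lambda)$. The \emph{Knapp--Stein $R$-group} $R_{\sigma_\lambda}$ is the stabilizer in $W(\sigma_\lambda)$ of a chamber of $W'(\sigma_\lambda)$, so that
\[
W(\sigma_\lambda)=W'(\sigma_\lambda)\rtimes R_{\sigma_\lambda}.
\]

\begin{thm}[Harish-Chandra, Silberger {\cite{Sil78, Sil79}}; see also \cite{OS13}]\label{KS}
Let $\lambda\in\ma$, and identify $\cW_\lambda$ with $W(\sigma_\lambda)$ by \eqref{stab}. For $\gamma\in W'(\sigma_\lambda)$ the operator $U_\gamma(\lambda)$ is a scalar. As $\gamma$ runs over representatives of $W(\sigma_\lambda)/W'(\sigma_\lambda)$, the operators $U_\gamma(\lambda)$ form a basis of $\End_G(\pi_\lambda)$.
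\end{thm}

\subsection{The Plancherel isomorphism}
Call two pairs $(M,\sigma)$ equivalent if they differ by conjugation and a unitary unramified twist. Let $e_{K_0}$ be the idempotent attached to an open subgroup $K_0$ of $K$.

\begin{thm}[Harish-Chandra {\cite[VII, VIII]{Wal03}}; Plymen \cite{Ply90}]\label{PW}
The algebra $\cS(G)$ is a direct sum of two-sided ideals $\cS(G)_\sigma$, one for each equivalence class of pairs $(M,\sigma)$. The algebra $C_r^*(G)$ is the $C^*$-direct sum of their closures $C_r^*(G)_\sigma$. The map $\varphi\mapsto(\lambda\mapsto\pi_\lambda(\varphi))$ identifies $e_{K_0}\cS(G)_\sigma e_{K_0}$ with the algebra of smooth functions $f:\ma\to\End(H^{K_0})$ such that
\[
f(\gamma\lambda)=U_\gamma(\lambda)f(\lambda)U_\gamma(\lambda)^{-1}\qquad(\gamma\in\cW).
\]
It identifies $e_{K_0}C_r^*(G)_\sigma e_{K_0}$ with the algebra of continuous functions satisfying the same condition.
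\end{thm}

We call $\cS(G)_\sigma$ and $C_r^*(G)_\sigma$ the \emph{blocks} attached to $\sigma$.

\section{Structure of the blocks}\label{structure}

In this section we assemble the groups $R_{\sigma_\lambda}$ into one finite group acting on one compact space. We then do the same for their cocycles, and show that these data determine the blocks.

\subsection{Affine $R$-groups}
By (J1), the zero set of $\mu_\alpha$ is a locally finite union of affine hyperplanes parallel to $\ma_\alpha$. Let $\cZ$ be the set of all these hyperplanes, as $\alpha$ varies. It is stable under $\cW$ by \eqref{mu inv}.

Let $h\in\cZ$ be parallel to $\ma_\alpha$, and let $\lambda\in h$. Then $s_\alpha\in W(\sigma_\lambda)$, and the corresponding element of $\cW_\lambda$ is the orthogonal reflection $s_h$ in $h$. The $s_h$ therefore generate a normal subgroup $\cW'$ of $\cW$.

Fix a connected component $C$ of the complement of the hyperplanes. The following facts hold for any proper action generated by the reflections in a stable set of hyperplanes \cite[V.3]{Bou68}. The group $\cW'$ is a Coxeter group on the reflections in the walls of $C$, and it permutes the components simply transitively. Every $h\in\cZ$ is a $\cW'$-translate of a wall of $C$. The closure $\overline C$ maps homeomorphically onto $\ma/\cW'$. Finally, $\cW'_\lambda$ is generated by the $s_h$ with $\lambda\in h$, so that \eqref{stab} restricts to
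\begin{equation}\label{stab'}
\cW'_\lambda\s W'(\sigma_\lambda).
\end{equation}
We define the \emph{affine $R$-group} of the block by
\[
\cR=\{\gamma\in\cW:\gamma C=C\}.
\]
Then $\cW=\cW'\rtimes\cR$.

Let $V$ be the intersection of the $\ma_\alpha$ for which $\mu_\alpha$ has a zero, with $V=\ma$ if $\cZ$ is empty. Put
\[
\Lambda=2\Lambda_0\cap V,\qquad \cW_0=\cW'\Lambda,\qquad \Gamma=\cW/\cW_0,\qquad X=\ma/\cW_0 .
\]
The linear parts of $\cW$ preserve $V$ and $\Lambda_0$, so $\Lambda$ and $\cW_0$ are normal in $\cW$. Since $\Lambda\subset\cR$, we have $\Gamma\s\cR/\Lambda$. We write $C^\infty(X)$ for the algebra of smooth $\cW_0$-invariant functions on $\ma$.

\begin{lm}\label{geometry}
\begin{enumerate}[(a)]
\item We have $X=\Delta\times V/\Lambda$, where $\Delta$ is a product of closed simplices and $V/\Lambda$ is a compact torus.
\item The group $\Gamma$ is finite. It acts diagonally on $X$, by affine maps on each of the two factors.
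\item If $x\in X$ is the image of $\lambda$, then $\Gamma_x\s\cW_\lambda/\cW'_\lambda\s R_{\sigma_\lambda}$.
\end{enumerate}
\end{lm}

\begin{proof}
Each $h\in\cZ$ is invariant under translation by $V$. Hence $\overline C=\Delta\times V$ with $\Delta\subset V^\perp$. The normals to the hyperplanes span $V^\perp$, and all $\Lambda_0$-translates of a member of $\cZ$ lie in $\cZ$. So $\Delta$ is bounded, and it is a product of simplices by \cite[V.3.8, V.3.9]{Bou68}. The space $V$ is the fixed space of a subgroup of $W_M$. Averaging over this subgroup shows that $V$ is spanned by vectors of $\Lambda_0$. Thus $\Lambda$ is a lattice in $V$, and (a) follows.

The group $\cW$ acts properly and $\cW_0$ acts with compact quotient, so $\Gamma$ is finite. An element of $\cR$ is an affine map whose linear part preserves $V^\perp$ and $V$. It is thus a product of affine maps of these two spaces. This proves (b).

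The map $\cW_\lambda\to\Gamma_x$ is surjective, with kernel $\cW_0\cap\cW_\lambda$. The group $\cW'$ does not change the $V$-component of a point, while $\Lambda$ translates it. So the kernel is $\cW'_\lambda$, and (c) follows from \eqref{stab} and \eqref{stab'}.
\end{proof}

\subsection{The cocycle}
By Proposition \ref{operators}, the maps
\[
(\lambda,v)\mapsto(\gamma\lambda,\,zU_\gamma(\lambda)v)\qquad(\gamma\in\cW,\ z\in\TT)
\]
form a group $\tW$ of automorphisms of $\ma\times H$. It is a central extension of $\cW$ by $\TT$.

\begin{lm}\label{lift}
The groups $\cW'$ and $\Lambda$ lift isomorphically to normal subgroups of $\tW$, in such a way that $\cW'_\lambda$ acts trivially on $\{\lambda\}\times H$ for every $\lambda$.
\end{lm}

\begin{proof}
Let $h\in\cZ$. For $\lambda\in h$, the operator $U_{s_h}(\lambda)$ is a scalar by Theorem \ref{KS}. Its square is independent of $\lambda$ by Proposition \ref{operators}. As $h$ is connected, the scalar itself is constant. So $s_h$ has a unique lift $\tilde s_h$ which acts trivially on $h\times H$. By uniqueness, conjugation by a lift of $\gamma$ sends $\tilde s_h$ to $\tilde s_{\gamma h}$.

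Suppose that $s_hs_{h'}$ has finite order $m$, the case $h=h'$ included. Then $h$ and $h'$ have a common point $\lambda$. The element $(\tilde s_h\tilde s_{h'})^m$ lies in $\TT$ and acts trivially on $\{\lambda\}\times H$, so it is $1$. Thus the lifts attached to the walls of $C$ satisfy the Coxeter relations, and they define a lift of $\cW'$. It contains every $\tilde s_h$, since $h$ is a $\cW'$-translate of a wall. Hence it is normal. The group $\cW'_\lambda$ is generated by the $s_h$ with $\lambda\in h$, so it acts trivially on the fiber over $\lambda$.

We lift $\nu\in\Lambda$ to $(\lambda,v)\mapsto(\lambda+\nu,v)$. Since $U_\gamma$ is $2\Lambda_0$-periodic, conjugation by a lift of $\gamma$ sends the lift of $\nu$ to that of $w\nu$, where $w$ is the linear part of $\gamma$.
\end{proof}

As $\cW'\cap\Lambda=1$, we may now regard $\cW_0$ as a normal subgroup of $\tW$. The quotient $\widetilde\Gamma=\tW/\cW_0$ is a central extension of $\Gamma$ by $\TT$. Let $c$ be a normalized $2$-cocycle representing it. We also have $\tW=\cW'\rtimes\widetilde\cR$, where $\widetilde\cR$ is the inverse image of $\cR$.

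For $D=C(X)$ or $C^\infty(X)$, the twisted crossed product $D\rtimes_{\bar c}\Gamma$ is the algebra $\bigoplus_{g\in\Gamma}Du_g$, with
\[
u_gu_{g'}=\overline{c(g,g')}\,u_{gg'},\qquad u_g\varphi u_g^{-1}=\varphi\circ g^{-1}.
\]

\subsection{Main theorem}
For $C^*$-algebras, Morita equivalence means strong Morita equivalence. For $\cS(G)_\sigma$, which has local units, it refers to the category of nondegenerate modules.

\begin{thm}\label{main}
Let $\sigma$ be a discrete series representation of a Levi subgroup of $G$, and let $X$, $\Gamma$ and $c$ be as above.
\begin{enumerate}[(a)]
\item The block $C_r^*(G)_\sigma$ is Morita equivalent to $C(X)\rtimes_{\bar c}\Gamma$, and the block $\cS(G)_\sigma$ is Morita equivalent to $C^\infty(X)\rtimes_{\bar c}\Gamma$.
\item If $G$ is quasi-split and $\sigma$ is generic, the same holds with the untwisted crossed products $C(X)\rtimes\Gamma$ and $C^\infty(X)\rtimes\Gamma$.
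\end{enumerate}
\end{thm}

The group $\Gamma$ fixes the barycenter $b$ of $\Delta$. So $X$ retracts equivariantly onto $\{b\}\times V/\Lambda$, along straight lines. Homotopy invariance of $K$-theory gives the first consequence.

\begin{cor}\label{ktheory}
We have
\[
K_*(C_r^*(G))\s\bigoplus_{(M,\sigma)}K_*\big(C(V/\Lambda)\rtimes_{\bar c}\Gamma\big),
\]
the sum being over equivalence classes of pairs. Suppose that $V=0$ for a given pair. Then $\Gamma\s R_{\sigma_b}$, and every $R$-group in the block embeds in this one. In that case $K_1(C_r^*(G)_\sigma)=0$, and $K_0(C_r^*(G)_\sigma)$ is free of rank the number of inequivalent constituents of $\pi_b$.
\end{cor}

The second consequence passes from a transfer of $R$-groups to a transfer of blocks.

\begin{cor}\label{transfer}
Consider two triples $(G_j,M_j,\sigma_j)$, $j=1,2$. Suppose that an affine isomorphism $\ma_1\to\ma_2$ carries $(\cW_1,\cZ_1,C_1)$ to $(\cW_2,\cZ_2,C_2)$, and that the central extensions $\widetilde\cR_1$ and $\widetilde\cR_2$ then have the same class. Then the two $C^*$-blocks are Morita equivalent, and so are the two Schwartz blocks. The condition on extensions holds if $V_1=0$ and the Knapp--Stein cocycles at the two barycenters split.
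\end{cor}

\begin{rem}
\begin{enumerate}[1.]
\item Take the unramified principal series of $SL_2(F)$, with $\ma=\RR$ and $\Lambda_0=\ZZ$. The group $\cW$ is generated by the reflections in the points of $\frac12\ZZ$, and $\cZ=\ZZ$. Thus $X=[0,1]$, and $\Gamma$ is generated by $t\mapsto1-t$. The Weyl reflection lies in $W'$ at $t=0$ and in the $R$-group at $t=\frac12$. These are different elements of $\cW$, which is the reason for passing to the universal cover.

\item Let $F$ have characteristic $0$, and let $G$ be $Sp_{2n}(F)$ or split $SO_{2n+1}(F)$. Let $\sigma=\delta^{\otimes e}\otimes\tau$, where $e\geq2$, $\delta$ is a self-dual discrete series representation of $GL_k(F)$, and $\tau$ is a discrete series representation of a smaller group of the same type as $G$. Scale the parameter so that $\delta_t\s\delta$ exactly for $t\in\ZZ$. By \cite{Gol94}, $\cW$ is the Coxeter group of type $\widetilde C_e$. The set $\cZ$ consists of the hyperplanes $t_i\pm t_j\in\ZZ$, together with $t_i\in a+\ZZ$ for those $a\in\{0,\frac12\}$ for which $\delta_a\otimes\tau$ induces irreducibly. Let $r$ be the number of remaining values of $a$. Then $V=0$ and $\Gamma\s(\ZZ/2\ZZ)^r$. The cocycle splits by \cite{Her93}. So the $C^*$-block is Morita equivalent to $C(\Delta)\rtimes(\ZZ/2\ZZ)^r$, and its $K_0$ has rank $2^r$. The inputs here, namely rank one reducibility and the splitting of the cocycle, are what \cite{CG} transfers to inner forms under the hypotheses made there.
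\end{enumerate}
\end{rem}

We turn to the proofs of Theorem \ref{main} and Corollary \ref{transfer}. By a \emph{bundle} we mean a smooth Hermitian vector bundle $E$ of finite rank over $\ma$, with a smooth unitary action of $\tW$ which covers the action on $\ma$ and in which $\TT$ acts by scalar multiplication. For two bundles, $\cW$ acts on $\Hom(E',E)$. Let $\cA(E)$ and $\cA^\infty(E)$ be the algebras of continuous and of smooth $\cW$-invariant sections of $\End(E)$.

We call $E$ \emph{full} if, for every $\lambda$, the group $\cW'_\lambda$ acts trivially on $E_\lambda$, and $E_\lambda$ contains every irreducible representation of $\tW_\lambda/\cW'_\lambda$ in which $\TT$ acts by scalar multiplication.

\begin{lm}\label{morita}
Let $E$ and $E'$ be full bundles. There are finitely many smooth invariant sections $a_i$ of $\Hom(E',E)$ with $\sum_ia_i^*a_i=1$. The algebras $\cA(E)$ and $\cA(E')$ are Morita equivalent, and so are $\cA^\infty(E)$ and $\cA^\infty(E')$.
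\end{lm}

\begin{proof}
Fix $\lambda$. The representations $E'_\lambda$ and $E_\lambda$ of the compact group $\tW_\lambda$ have the same irreducible constituents. So there are finitely many equivariant maps $E'_\lambda\to E_\lambda$ with no common kernel. Extend each to a smooth section whose support is compact and meets $\cW\lambda$ only in $\lambda$. Sum its translates under $\cW$ and divide by $|\cW_\lambda|$. The sum is locally finite, and it is an invariant section with the prescribed value at $\lambda$.

These sections have no common kernel on a $\cW$-stable neighborhood of $\lambda$. Since $\ma/\cW$ is compact, we obtain finitely many invariant sections $a_i'$ such that $A=\sum_i(a_i')^*a_i'$ is positive definite everywhere. Then $A^{-1/2}$ is smooth and invariant, and we take $a_i=a_i'A^{-1/2}$.

Let $p$ and $p'$ be the two projections in $\cA^\infty(E\oplus E')$. We have shown that $p'=\sum_ia_i^*pa_i$. So $p$ generates the algebra as a two-sided ideal, and by symmetry so does $p'$. Hence $\cA^\infty(E)$ and $\cA^\infty(E')$ are full corners of one algebra. The same holds for $\cA(E)$ and $\cA(E')$ in the $C^*$-algebra $\cA(E\oplus E')$.
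\end{proof}

\begin{lm}\label{induced full}
For every sufficiently small $K_0$, the bundle $E(K_0)=\ma\times H^{K_0}$ is full. The blocks $C_r^*(G)_\sigma$ and $\cS(G)_\sigma$ are then Morita equivalent to $\cA(E(K_0))$ and $\cA^\infty(E(K_0))$, respectively.
\end{lm}

\begin{proof}
The constituents of all the $\pi_\lambda$ lie in one Bernstein component. For small $K_0$ they therefore all have nonzero $K_0$-fixed vectors \cite{Ber84}. As $\pi_\lambda$ is semisimple, $\End_G(\pi_\lambda)$ then acts faithfully on $H^{K_0}$. By Lemma \ref{lift}, $\cW'_\lambda$ acts trivially. By Theorem \ref{KS}, the twisted group algebra of $\cW_\lambda/\cW'_\lambda$ defined by the extension $\tW_\lambda/\cW'_\lambda$ maps isomorphically onto $\End_G(\pi_\lambda)$. A faithful module over a semisimple algebra contains every simple module. So $E(K_0)$ is full.

Let $e$ be the component of $e_{K_0}$ in $\cS(G)_\sigma$. By Theorem \ref{PW}, the corners cut out by $e$ are $\cA^\infty(E(K_0))$ and $\cA(E(K_0))$. For $K_1\subset K_0$, apply Lemma \ref{morita} to $E=E(K_0)$ and $E'=E(K_1)$. Since $E\subset E'$, the $a_i$ lie in $e_{K_1}\cS(G)_\sigma e_{K_1}$, and $\sum_ia_i^*ea_i$ is the unit of this algebra. Thus $e$ generates $\cS(G)_\sigma$ as a two-sided ideal, and it generates a dense ideal of $C_r^*(G)_\sigma$.
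\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the two lemmas, it is enough to find a full bundle whose algebras are the stated crossed products.

(a) Let $L$ be the twisted group algebra spanned by the $u_g$, with the $u_g$ as an orthonormal basis. The operators $r_g(y)=yu_g^{-1}$ satisfy $r_gr_{g'}=c(g,g')r_{gg'}$. They make $L$ a unitary representation of $\widetilde\Gamma$, and hence $E_0=\ma\times L$ is a bundle. By Lemma \ref{geometry}(c), $\tW_\lambda/\cW'_\lambda$ is the inverse image of $\Gamma_x$ in $\widetilde\Gamma$. The space $L$ is free over the twisted group algebra of $\Gamma_x$. So $E_0$ is full.

Since $\cW_0$ acts trivially on $L$, the algebra $\cA(E_0)$ consists of the continuous functions $f:X\to\End(L)$ with $f(gx)=r_gf(x)r_g^{-1}$. Define a $*$-homomorphism from $C(X)\rtimes_{\bar c}\Gamma$ to this algebra by sending $\varphi u_g$ to the function
\[
x\mapsto\big(u_{g'}\mapsto\varphi(gg'x)\,u_gu_{g'}\big).
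\]
An invariant $f$ is determined by the function $x\mapsto f(x)u_1$, because the vectors $r_gu_1$ span $L$. For the image of $\sum_g\varphi_gu_g$, this function is $\sum_g\varphi_g(gx)u_g$. Every continuous function $X\to L$ arises in this way exactly once. So the homomorphism is bijective. The same formulas identify $C^\infty(X)\rtimes_{\bar c}\Gamma$ with $\cA^\infty(E_0)$.

(b) For a suitable Whittaker datum of $G$, the space of Whittaker functionals on $\pi_\lambda$ has dimension one for every $\lambda$. It is spanned by the Jacquet integral $\Omega_\lambda$, which is a holomorphic function of $\chi_\lambda$ and is nonzero at every point \cite{Rod73, CS80, Sha81}. Since $\ma/\Lambda_0$ is compact, we may choose $K_0$ so that $\Omega_\lambda$ is nonzero on $H^{K_0}$ for every $\lambda$.

Let $\cL_\lambda$ be the orthogonal complement in $H^{K_0}$ of the kernel of $\Omega_\lambda$. By uniqueness, $\Omega_{\gamma\lambda}\circ U_\gamma(\lambda)$ is proportional to $\Omega_\lambda$. As $U_\gamma(\lambda)$ is unitary, $\cL$ is a $\tW$-stable smooth line subbundle of $E(K_0)$. In particular $\cW'_\lambda$ acts trivially on $\cL_\lambda$.

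Let $\CC[\Gamma]$ be the ordinary regular representation. The irreducible representations required in the definition of fullness are the tensor products of $\cL_\lambda$ with the irreducible representations of $\Gamma_x$. So $E_1=\cL\otimes\CC[\Gamma]$ is full. We have $\End(E_1)=\ma\times\End(\CC[\Gamma])$, equivariantly. The computation in (a), with $c=1$, identifies $\cA(E_1)$ and $\cA^\infty(E_1)$ with the untwisted crossed products.
\end{proof}

\begin{proof}[Proof of Corollary \ref{transfer}]
Since $\tW_j=\cW'_j\rtimes\widetilde\cR_j$, the hypotheses identify the two groups $\tW_j$, together with their subgroups $\cW'_j$ and $\TT$. The bundles given by Lemma \ref{induced full} are then full bundles for the same group, and Lemma \ref{morita} applies. If $V_1=0$, then $\cR_j$ fixes the barycenter, and $\widetilde\cR_j$ is the extension defined by the self-intertwining operators at that point. This gives the last assertion.
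\end{proof}

\section{Torsion in $K$-theory}\label{sec torsion}

In this section $F$ is a finite extension of $\QQ_p$, with ring of integers $\mathfrak o$ and residue field of order $q$. We show that the affine $R$-group can be the fundamental group of a flat manifold with torsion in its cohomology. All the $R$-groups in such a block are trivial. The construction builds on Roche's observation \cite{Roc02} that, for $SL_n$, the stabilizer of an inertial class need not have a fixed point. We write $K_0(\cH(G))$ for the Grothendieck group of finitely generated projective smooth representations.

\begin{thm}\label{torsion}
\begin{enumerate}[(a)]
\item The group $K_1(C_r^*(SL_6(F)))$ contains an element of order $2$.
\item Let $d\geq2$, and suppose that $\mathfrak o^\times$ has a character of order $d^2$. Let $G=SL_{2d^2}(F)$. Then both $K_0(C_r^*(G))$ and $K_0(\cH(G))$ contain a subgroup isomorphic to $(\ZZ/d\ZZ)^2$.
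\end{enumerate}
\end{thm}

\begin{rem}
The hypothesis of (b) holds if the prime-to-$p$ part of $d^2$ divides $q-1$. Thus it holds for every $F$ when $d$ is a power of $p$, and for every $d$ after an unramified extension of $F$. By the Baum--Connes isomorphism \cite{Laf02}, the equivariant $K$-homology of the building has torsion as well. The blocks we use are not Iwahori-spherical, so they do not answer the corresponding question for affine Hecke algebras raised in \cite{Sol18}.
\end{rem}

Let $I$ be a finite set. For $i\in I$, let $\rho_i$ be a unitary supercuspidal representation of $GL_{n_i}(F)$. Characters of $F^\times$ twist such representations through the determinant. We assume that
\begin{equation}\label{distinct}
\rho_i\otimes\chi\s\rho_{i'}\text{ with $\chi$ unramified}\quad\Longrightarrow\quad i=i'\text{ and }\chi=1.
\end{equation}
Put $n=\sum n_i$, $G=SL_n(F)$, $\widetilde M=\prod_iGL_{n_i}(F)$ and $M=\widetilde M\cap G$. For $z\in(\CC^\times)^I$, let
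\[
\tilde\sigma_z=\bigotimes_i\big(\rho_i\otimes z_i^{\val\det}\big),
\]
and let $\tilde\pi_z$ be the representation of $GL_n(F)$ induced from it. By \cite{BZ77} and \eqref{distinct}, the $\tilde\pi_z$ are irreducible, generic and pairwise inequivalent. The restrictions $\sigma_z=\tilde\sigma_z|_M$ and $\pi_z=\tilde\pi_z|_G=i_P(\sigma_z)$ depend only on the image of $z$ in
\[
T=(\CC^\times)^I/\CC^\times,
\]
which is the group of unramified characters of $M$. Let $T_u$ be its maximal compact subgroup.

Consider the characters $\xi$ of $F^\times$ which permute the inertial classes of the $\rho_i$. They act on $(\CC^\times)^I$ by the rule $\tilde\pi_{\xi\cdot z}\s\tilde\pi_z\otimes\xi$, and the unramified ones act by scalars. The quotient $D$ by the unramified characters therefore acts on $T$. It is finite, because $\xi^n$ is unramified for every such $\xi$. Each element of $D$ acts by a permutation of the coordinates followed by a translation by an element of $T_u$.

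\begin{pro}\label{flat}
Suppose that $D$ acts freely on $T$. Then $\sigma=\sigma_1$ is irreducible, and $C_r^*(G)_\sigma$ is Morita equivalent to $C(T_u/D)$. The Bernstein block of $(M,\sigma)$ is equivalent to the category of modules over $\CC[T/D]$.
\end{pro}

\begin{proof}
We use Clifford theory for $G\subset GL_n(F)$ and for $M\subset\widetilde M$ \cite{Tad92}. Irreducible representations $\tau,\tau'$ of the larger group restrict to semisimple representations of finite length. The dimension of the space of maps between the restrictions is the number of characters $\xi$ with $\tau\otimes\xi\s\tau'$.

Suppose that $\tilde\pi_z\otimes\xi\s\tilde\pi_z$. Then $\xi$ is unramified, by freeness. It acts on $z$ by a scalar, so $\xi=1$. Hence $\pi_z$ and $\sigma_z$ are irreducible, and they are generic for every Whittaker datum. Next, ${}^w\sigma_z\s\sigma_{z'}$ holds exactly when ${}^w\tilde\sigma_z\otimes\xi\s\tilde\sigma_{z'}$ for some $\xi$. It follows that $\sigma_z$ and $\sigma_{z'}$ are $W_M$-conjugate exactly when $z'\in Dz$. Taking $z'=z$, we get $\xi=1$, and then $w=1$ by \eqref{distinct}.

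Thus $\cW$ acts freely on $\ma$, with quotient $T_u/D$. So $\Gamma$ acts freely on $X$ with the same quotient, and $C(X)\rtimes\Gamma$ is Morita equivalent to $C(T_u/D)$. Theorem \ref{main}(b) gives the first equivalence.

By \cite{Ber84}, the center of the Bernstein block is $\CC[T/D]$, and its irreducible objects are the $\pi_z$. Let $\mathcal G$ be the component in this block of a compactly induced Gelfand--Graev representation. It is finitely generated and its endomorphism ring is the center \cite{BH03}. It is also projective \cite[Appendix]{CS19}. Every $\pi_z$ is a quotient of $\mathcal G$, because its contragredient is generic for every Whittaker datum. So $\mathcal G$ is a progenerator, which gives the second equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
For a character $\omega$ of $F^\times$ of finite order, Lemma \ref{self-twist} provides a unitary supercuspidal representation $\rho(\omega)$ whose group of self-twists is exactly $\langle\omega\rangle$. Representations with different groups of self-twists are not twists of one another.

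(a) Let $\eta$ be a ramified quadratic character, and let $\varepsilon$ be the unramified quadratic character. Take
\[
(\rho_1,\rho_2,\rho_3,\rho_4)=(1,\ \eta,\ \rho(\eta),\ \rho(\eta\varepsilon)).
\]
Then $n=6$ and \eqref{distinct} holds. Looking at $\rho_1$ and $\rho_2$, we see that $D$ is generated by $\eta$. Since $\rho_4\otimes\eta\s\rho_4\otimes\varepsilon$, the action is
\[
(z_1,z_2,z_3,z_4)\mapsto(z_2,z_1,z_3,-z_4).
\]
It changes the sign of $z_4/z_3$, so it is free on $T$. Setting $z_3=1$, we find that $T_u/D$ is the mapping torus of the map $f$ which exchanges the two factors of $\TT^2$. On $K^0(\TT^2)=\ZZ^2$, the map $f^*$ fixes the unit and changes the sign of the Bott class. The exact sequence of a mapping torus embeds $\operatorname{coker}(1-f^*)=\ZZ\oplus\ZZ/2\ZZ$ in $K^1(T_u/D)$. Now apply Proposition \ref{flat}.

(b) Let $\eta$ be a character of $F^\times$ of order $d^2$ whose restriction to $\mathfrak o^\times$ also has order $d^2$. Let $\varepsilon$ be the unramified character with value $\zeta=e^{2\pi i/d}$ at a uniformizer. Take
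\[
I=\{0,1\}\times\{0,\dots,d-1\},\qquad \rho_{j,k}=\rho(\eta^d\varepsilon^{-j})\otimes\eta^k .
\]
Then $n=2d^2$. The groups $\langle\eta^d\rangle$ and $\langle\eta^d\varepsilon^{-1}\rangle$ are distinct. Each restricts isomorphically onto the group generated by $\eta^d|_{\mathfrak o^\times}$. It follows that \eqref{distinct} holds, and that $D$ is cyclic of order $d^2$, generated by the class $g$ of $\eta$. Since $\rho_{j,d-1}\otimes\eta\s\rho_{j,0}\otimes\varepsilon^j$, the action is
\[
(gz)_{j,k+1}=z_{j,k}\quad(k<d-1),\qquad (gz)_{j,0}=\zeta^jz_{j,d-1}.
\]

The function $\prod_kz_{1,k}/z_{0,k}$ on $T$ is multiplied by $\zeta$ under $g$. So $g^m$ has no fixed point unless $d$ divides $m$. The element $g^{dm}$ multiplies $z_{j,k}$ by $\zeta^{jm}$, so it has no fixed point in $T$ unless $d$ divides $m$. Hence the action is free. Put $Y=T/D$ and $Y_u=T_u/D$. Then $Y$ is a smooth affine variety, and the polar decomposition retracts it onto $Y_u$ by deformation.

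We compute $H_1(Y_u,\ZZ)$. The fundamental group of $T_u$ is generated by the coordinate vectors $e_{j,k}$, with the one relation $\sum e_{j,k}=0$. Lift $g$ to the affine map $\tilde g$ of the universal cover which permutes the index $k$ cyclically and then translates by $e_{1,0}/d$. Then $\tilde g^{d^2}$ is the translation by $\sum_ke_{1,k}$. In the abelianization of $\pi_1(Y_u)$, the class $e_j$ of $e_{j,k}$ does not depend on $k$. So $H_1(Y_u,\ZZ)$ has generators $e_0,e_1,\tilde g$ and relations
\[
d(e_0+e_1)=0,\qquad d(d\tilde g-e_1)=0.
\]
The elements $e_0+e_1$, $d\tilde g-e_1$ and $\tilde g$ form a basis of the free abelian group on these generators. Therefore
\[
H_1(Y_u,\ZZ)\s\ZZ\oplus(\ZZ/d\ZZ)^2,
\]
and the torsion subgroup of $H^2(Y,\ZZ)=H^2(Y_u,\ZZ)$ is $(\ZZ/d\ZZ)^2$.

Every class in this subgroup is the Bockstein of the class of a $\ZZ/d\ZZ$-covering of $Y$. Finite coverings are algebraic. So the class is $c_1(L)$ for an algebraic line bundle $L$ with $L^{\otimes d}$ trivial. The element $y=[L]-1$ has rank zero, so it is nilpotent, both in $K_0(\CC[Y])$ and in $K^0(Y_u)$. The relation
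\[
0=(1+y)^d-1=y\Big(d+\binom d2y+\cdots\Big)
\]
shows that $y$ vanishes after tensoring with $\QQ$. Thus, in either $K$-group, these elements generate a finite subgroup, which the homomorphism $c_1$ maps onto $(\ZZ/d\ZZ)^2$. A finite abelian group contains a copy of each of its quotients. By Proposition \ref{flat}, the groups $K^0(Y_u)$ and $K_0(\CC[Y])$ are direct summands of $K_0(C_r^*(G))$ and $K_0(\cH(G))$, respectively. This proves (b).
\end{proof}

\appendix

\section{Supercuspidal representations with prescribed self-twists}\label{app}

Here $F$ is a finite extension of $\QQ_p$.

\begin{lm}\label{self-twist}
Let $\omega$ be a character of $F^\times$ of finite order $d$. There is a unitary supercuspidal representation $\rho$ of $GL_d(F)$ such that $\rho\otimes\xi\s\rho$ if and only if $\xi\in\langle\omega\rangle$.
\end{lm}

\begin{proof}
Let $E/F$ be the cyclic extension of degree $d$ attached to $\omega$. Choose $m$ so large that $\exp:\mathfrak p_E^m\to1+\mathfrak p_E^m$ is an isomorphism. It commutes with $\Gal(E/F)$. Let $\psi$ be a nontrivial character of $F$, and let $\beta$ generate $E$ over $F$. After dividing $\beta$ by a large power of $p$, we may assume that
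\[
x\mapsto\psi\big(\tr_{E/F}(d(\tau\beta-\beta)x)\big)
\]
is nontrivial on $\mathfrak p_E^m$ for every $\tau\neq1$ in $\Gal(E/F)$. Extend $\exp x\mapsto\psi(\tr_{E/F}(\beta x))$ to a unitary character $\theta$ of $E^\times$. Then $\theta^d$, and hence $\theta$, has trivial stabilizer in $\Gal(E/F)$. So the representation $\phi=\Ind_{W_E}^{W_F}\theta$ of the Weil group is irreducible.

If $\xi\in\langle\omega\rangle$, then $\phi\otimes\xi\s\phi$. Conversely, suppose that $\phi\otimes\xi\s\phi$. Taking determinants gives $\xi^d=1$. Restricting to $W_E$ gives $\theta\cdot(\xi\circ N_{E/F})=\theta^\tau$ for some $\tau$. Raising this to the power $d$, we get $\tau=1$. Hence $\xi\circ N_{E/F}=1$, that is, $\xi\in\langle\omega\rangle$.

The local Langlands correspondence \cite{HT01, Hen00} is a bijection from irreducible $d$-dimensional representations of $W_F$ to supercuspidal representations of $GL_d(F)$. It commutes with twisting and matches determinants with central characters. We take for $\rho$ the representation corresponding to $\phi$.
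\end{proof}

\end{document}
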